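\documentclass[twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\F{{\mathbb F}}
\newcommand\cP{{\mathcal P}}
\newcommand\cG{{\mathcal G}}
\newcommand\cB{{\mathcal B}}
\newcommand\Per{{\rm Per}}
\newcommand\Fix{{\rm Fix}}
\newcommand\Alt{{\rm Alt}}
\newcommand\eps{\varepsilon}
\newcommand\sw[3]{\langle\,#1\,|\,#2\,|\,#3\,\rangle}
\newcommand\df[1]{\textbf{\textit{#1}}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\begin{document}

\title{\bf Periodic Points of H\'enon Maps\\ with Fixed Jacobian:\\
Irreducibility and Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
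\maketitle

\begin{abstract}
The H\'enon maps of degree $d$ and Jacobian $b$, with a marked point of period
$n$, form an affine algebraic variety. For every $d\ge3$ and every $b\ne0$ we
decide when this variety is irreducible: it is reducible precisely when $b=1$
and $n\ge3$. When $b\ne1$ and $n\ge 3$, the Galois group of the points of period
$n$ contains the commutator subgroup of the group of all permutations commuting
with the dynamics. The proof uses finitely many explicit loops near infinity in
parameter space. We give applications to the independence of multipliers, and to
the distribution of cycles over finite fields.
\end{abstract}

\noindent{\bf Keywords:} H\'enon maps, periodic points, dynatomic varieties,
monodromy, automorphisms of the shift.
\smallskip

\noindent{\bf Mathematics Subject Classification (2020):} 37F80, 37P05, 37B10.

\section{Introduction}

Fix an integer $d\ge3$ and a complex number $b\ne0$. Let $\cP$ be the space of
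all complex polynomials of degree exactly $d$. Each $p\in\cP$ determines a
\df{H\'enon map}
$$H_p(x,y)~=~\big(p(x)-by,\;x\big)$$
with Jacobian $b$. We identify an orbit $(x_j,x_{j-1})\mapsto(x_{j+1},x_j)$ with
the sequence $(x_j)$, which satisfies
\begin{equation}\label{e-rec}
p(x_j)~=~x_{j+1}+b\,x_{j-1}\,.
\end{equation}
The \df{periodic variety} $\Per_n=\Per_n(d,b)$ is the closure of the set of pairs
consisting of a polynomial $p\in\cP$ and a point of period exactly $n$ under
$H_p$. For polynomials in one variable the analogous variety is always
irreducible, by theorems of Bousch, Morton, and Lau and Schleicher. For $b=1$ this
fails, since Equation~(\ref{e-rec}) is then unchanged by reversing time. We will
show that no other value of the Jacobian is exceptional, for any period.
\smallskip

The paper is arranged as follows. Section~\ref{s-var} states the two main
theorems and compares them with earlier work. Section~\ref{s-code} labels periodic
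points by symbol sequences, and treats the case $b=1$. Section~\ref{s-loop}
constructs loops in $\cP$ whose monodromy exchanges two symbols wherever they
stand between prescribed neighbors. Section~\ref{s-block} shows that these
exchanges act transitively on the sequences of each period, and
Section~\ref{s-gal} studies the group which they generate.
Section~\ref{s-app} contains the applications.

\section{The Periodic Varieties and their Monodromy}\label{s-var}

Let $\Fix_n\subset\cP\times\C^{\Z/n}$ be defined by the $n$ equations
(\ref{e-rec}). Up to the leading coefficient of $p$, the term of highest degree in
the $j$-th equation is $x_j^d$. Hence the coordinate ring of $\Fix_n$ is a free
module over that of $\cP$, with a basis consisting of the monomials with all
exponents less than $d$. Thus $\Fix_n\to\cP$ is finite and flat of degree $d^n$,
and every irreducible component maps onto $\cP$. (Compare \cite{FM}, \cite{CD}.)
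Since having period exactly $n$ is an open condition in $\Fix_n$, the variety
$\Per_n$ is a union of such components.

For $N\ge1$, let $\cP(N)\subset\cP$ be the Zariski open set where $H_p^{\circ n}$
has $d^n$ distinct fixed points for every $n\le N$. It is non-empty by
Lemma~\ref{l-code} below. The points of period at most $N$ form an unbranched
covering of $\cP(N)$.

\begin{definition}
The monodromy group of this covering will be denoted by $\Gamma_N$.
Equivalently, $\Gamma_N$ is the Galois group of the field generated by the points
of period at most $N$, over the field of rational functions on $\cP$.
\end{definition}

For $n\le N$, the irreducible components of $\Per_n$ correspond to the orbits of
$\Gamma_N$ on the set $X_n$ of points of period exactly $n$.

\begin{theo}\label{t-irr}
Let $d\ge3$ and $b\ne0$. If $b\ne1$, then $\Per_n(d,b)$ is irreducible for every
$n\ge1$. If $b=1$, it is irreducible for $n\le2$, and has at least $n+1$
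components for $n\ge3$.
\end{theo}

The set $X_n$ consists of $r_n$ cycles, where $\sum_{k|n}k\,r_k=d^n$. For example,
when $d=3$:
\begin{center}
\begin{tabular}{c|cccccc}
$n$ & 1 & 2 & 3 & 4 & 5 & 6\\ \hline
$r_n$ & 3 & 3 & 8 & 18 & 48 & 116
\end{tabular}
\end{center}
Let $\sigma$ be the permutation of $X_n$ given by the dynamics, and let
$W_n\cong(\Z/n)\wr S_{r_n}$ be the group of all permutations which commute with
$\sigma$. Then $\Gamma_N\subset W_1\times\cdots\times W_N$. If we choose one point
$z_i$ in each cycle, an element of $W_n$ has the form
$z_i\mapsto\sigma^{k_i}(z_{\pi(i)})$. The sign of $\pi$ and the
\df{total rotation} $\sum k_i\in\Z/n$ are homomorphisms, independent of these
choices. (Compare Boyle and Krieger \cite{BK}.) Let $K_n$ be their common kernel.
For $n\ge3$ we have $r_n\ge8$. The group $K_n$ is then perfect, has index $2n$, and
is the commutator subgroup of $W_n$.

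\begin{theo}\label{t-gal}
If $d\ge3$ and $b\ne0,1$, then
$$\Gamma_N~\supset~\{1\}\times\{1\}\times K_3\times\cdots\times K_N$$
for every $N\ge 3$. In particular, for $n\ge3$ the Galois group of the points of
period $n$ has index at most $2n$ in $W_n$.
\end{theo}

\begin{rem}[{\bf Earlier Work}]
For the family $z^d+c$ in one variable, the periodic curves are irreducible, and
the Galois groups are the full wreath products. See Bousch \cite{Bo}, Lau and
Schleicher \cite{LS}, and Morton \cite{M1}, \cite{M2}. For endomorphisms in higher
dimension, see Fakhruddin \cite{F} and Gorbovickis and Taflin \cite{GT}.

One can regard $b=0$ as a limit of the H\'enon family. The one variable theorem
then shows that $\Per_n(d,b)$ is irreducible when $b$ lies outside of some finite
set, depending on $n$. However, this argument does not identify the finite set, and
it does not produce a single non-zero algebraic number $b$ which works for all
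periods. I do not know of an earlier published result which does so.
Theorem~\ref{t-irr} says that the exceptional set is at most $\{1\}$. In
particular it covers Jacobians such as $-1$, or the other roots of unity $\ne1$,
for which the map is not a perturbation of a one dimensional one. For explicit
computations in low periods with $d=2$, including the splitting caused by
reversibility, see Endler and Gallas \cite{EG1}, \cite{EG2}.
\end{rem}

\begin{rem}[{\bf What is Not Proved}]
The argument needs three symbols, and says nothing about $d=2$. For $b=1$ we do
not determine the exact number of components. For $b\ne1$ we do not determine the
image of the Galois group in the abelian group $W_n/K_n$.

The omission of period two from Theorem~\ref{t-gal} is necessary. If $b=-1$, the
equations for period two read $p(x_0)=p(x_1)=0$, so the monodromy in period two is
determined by the monodromy of the fixed points.
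\end{rem}

\begin{rem}
Every $H_p$ is conjugate, under a map $(x,y)\mapsto(\lambda x+\mu,\lambda y+\mu)$,
to one for which $p$ is monic and centered. The possible choices of $(\lambda,\mu)$
form a cyclic covering of $\cP$. Therefore the monodromy group of the monic
centered family is a normal subgroup of $\Gamma_N$ with cyclic quotient, and it
contains every perfect subgroup. Thus Theorem~\ref{t-gal}, and hence irreducibility
for $n\ge3$ and $b\ne1$, holds for this family also.
\end{rem}

\section{Symbolic Coding near Infinity}\label{s-code}

Let $A=\{0,1,\ldots,d-1\}$. By a \df{labeled polynomial} we mean a polynomial
$P\in\cP$ with simple roots, together with a bijection between $A$ and the set of
roots. For $p=P/\eps$, Equation~(\ref{e-rec}) becomes
\begin{equation}\label{e-anti}
P(x_j)~=~\eps\,(x_{j+1}+b\,x_{j-1})\,.
\end{equation}
The limit $\eps\to0$ is the anti-integrable limit of Aubry and Abramovici
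\cite{AA}. (For H\'enon maps, compare Sterling and Meiss \cite{SM}.) The following
is well known.

\begin{lem}\label{l-code}
Fix $N$ and a compact set of labeled polynomials $P$. If $\eps>0$ is small enough,
then for each $n\le N$ and each $w\in A^{\Z/n}$ there is exactly one solution
$x\in\C^{\Z/n}$ of $(\ref{e-anti})$ with every $x_j$ close to the root labeled
$w_j$. These are all of the solutions, and they depend holomorphically on
$(P,\eps)$.
\end{lem}

{\bf Proof.} For $\eps=0$ these are $d^n$ simple solutions. They persist by the
implicit function theorem, and there can be no more than $d^n$.\qed\medskip

We call $w$, regarded as a periodic element of $A^\Z$, the \df{code} of $x$. By
uniqueness, $x$ and $w$ have the same period, and the dynamics corresponds to the
shift $(\sigma w)_j=w_{j+1}$. From now on $X_n$ is identified with the set of
sequences in $A^\Z$ of period exactly $n$.

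The space of labeled polynomials is connected, and codes are preserved if we move
$P$ along a path while keeping $\eps>0$ small. Hence $\Gamma_N$, {\it as a group of
permutations of codes, does not depend on the choice of $P$ or of $\eps$.} Taking a
path which joins two labelings of the same polynomial, we obtain the following.

\begin{lem}\label{l-perm}
Every permutation of the alphabet $A$, applied letter by letter, belongs to
$\Gamma_N$.\qed
\end{lem}

{\bf Proof of Theorem \ref{t-irr} when $n\le2$ or $b=1$.} Permutations of the
alphabet act transitively on $X_1$ and on $X_2$. This settles the case $n\le 2$ for
every $b$.

Now let $b=1$ and $n\ge3$. Each of the $n$ reflections $j\mapsto k-j$ of $\Z/n$
preserves Equation~(\ref{e-rec}), and so defines a deck transformation of our
covering. Hence the set of codes which it fixes is invariant under monodromy. Each
reflection fixes some element of $X_n$, namely a shift of $(0^{n-1}1)^\infty$ or of
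$(0^{n-2}11)^\infty$. No element of $X_n$ is fixed by two reflections, and
$(0^{n-2}21)^\infty$ is fixed by none. Thus there are at least $n+1$ orbits.\qed

\section{Loops near a Double Root}\label{s-loop}

\begin{definition}\label{d-sw}
Let $l,r,u,v$ be letters with
$$l\ne r\,,\qquad u\ne v\,,\qquad\{l,r\}\ne\{u,v\}\,.$$
The \df{switch} $\sw{l}{u,v}{r}$ is the map from $A^\Z$ to itself which exchanges
the letters $u$ and $v$, simultaneously, at all positions whose left neighbor is
$l$ and whose right neighbor is $r$.
\end{definition}

One of the letters $l,r$ is allowed to belong to $\{u,v\}$, but not both. If for
example $l\notin\{u,v\}$, then the switch changes neither a letter $l$, nor a letter
immediately to the right of a $u$ or $v$. It follows that each switch is an
involution. It commutes with $\sigma$, and therefore preserves each $X_n$.

\begin{theo}\label{t-sw}
If $b\ne0,1$, then every switch belongs to $\Gamma_N$, for every $N$.
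\end{theo}

\begin{rem}
Switches are examples of marker automorphisms of the shift. The idea of realizing
such automorphisms by loops in parameter space is due to Blanchard, Devaney and
Keen \cite{BDK}, who treated polynomials in one variable. For the quadratic
H\'enon family, with $b$ allowed to vary, see Bedford and Smillie \cite{BS}, Arai
\cite{Ar}, Lipa \cite{Li} and Cuezva \cite{Cu}.
\end{rem}

The proof will use a polynomial for which the roots labeled $u$ and $v$ have
collided. Let $\bar A$ be the alphabet obtained by identifying $u$ and $v$ to a
single symbol $*$. The image $\bar a\in\bar A$ of a letter $a$ will be called its
\df{type}. The conditions of Definition~\ref{d-sw} imply that $\bar l\ne\bar r$. Put
$\alpha_*=0$. For the other types $a$, choose complex numbers $\alpha_a$ which are
linearly independent over the field $\Q(b)$, and set
$$Q(x)~=~x^2\prod_{a\ne*}(1-x/\alpha_a)\,.$$
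The \df{threshold} of an ordered pair of types $(a,a')$ is the number
$b\,\alpha_a+\alpha_{a'}$. Let $\theta$ be the threshold of $(\bar l,\bar r)$.

\begin{lem}\label{l-thr}
If $b\ne0,1$, then no other pair of types has threshold $\theta$.
\end{lem}

{\bf Proof.} Regard each threshold as a linear form in the $\alpha_a$ with
$a\ne*$. Since $0$, $1$ and $b$ are distinct, a pair of distinct types can be read
off from the coefficients of its form, and at least one of these coefficients is
$1$ or $b$. For a pair of equal types, every coefficient is $0$ or $1+b$, and
neither of these numbers is $1$ or $b$.\qed\medskip

This is the only place where the hypothesis $b\ne1$ is needed.\medskip

{\bf Proof of Theorem \ref{t-sw}.} Consider the polynomials $p=Q/\eps+c$, where
$\eps>0$ is small and $c$ will describe a loop. Equation~(\ref{e-rec}) takes the
form
\begin{equation}\label{e-D}
Q(x_j)~=~\eps D_j\,,\qquad{\rm where}\quad D_j~=~x_{j+1}+b\,x_{j-1}-c\,.
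\end{equation}
A solution will always mean a periodic solution, of period at most $N$.\smallskip

{\bf Step 1. Estimates for all solutions.} Choose small disjoint closed disks
around the points $\alpha_a$. We may assume that $Q$ is univalent near each disk
around a simple root, and that $Q=\varphi^2$ near the disk around zero, where
$\varphi(x)=x+O(x^2)$ is univalent.

Applying (\ref{e-D}) at an index where $|x_j|$ is largest, we see that all
solutions are uniformly bounded as long as $|\eps c|\le1$ and $\eps\le1$. Hence
$|Q(x_j)|\le|\eps c|+O(\eps)$. We can therefore fix a small $\gamma>0$ so that, for
$|\eps c|\le\gamma$ and $\eps$ small, each $x_j$ lies in one of the disks. Thus each
position $j$ has a type, which does not change under continuation. Let $\theta_j$
be the threshold of the pair of types at $j-1$ and $j+1$. Fix $C$ so that
$|x'+bx|\le C/2$ whenever $x$ and $x'$ lie in the disks. For $|c|\le C$ we have
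$Q(x_j)=O(\eps)$, and therefore
\begin{equation}\label{e-est}
x_j=\alpha_a+O(\eps)~~\hbox{for type }a\ne*\,,\qquad
x_j=O(\sqrt\eps)~~\hbox{for type }*\,,
\end{equation}
\begin{equation}\label{e-est2}
D_j~=~\theta_j-c+O(\sqrt\eps)\,.
\end{equation}

Call a position of type $*$ \df{active} if $\theta_j=\theta$, and \df{passive}
otherwise. By Lemma~\ref{l-thr}, it is active if and only if its neighbors have
types $\bar l$ and $\bar r$, in this order. Since these two types are not both $*$,
two active positions are never adjacent.

All of the parameters used below will satisfy
\begin{equation}\label{e-low}
|D_j|~\ge~\kappa\sqrt\eps\qquad\hbox{at all positions of type $*$, for all
solutions,}
\end{equation}
with $\kappa>0$ independent of $\eps$. This implies that every $|Q'(x_j)|$ is at
least a constant times $\eps^{3/4}$, and hence is greater than $\eps(1+|b|)$. The
Jacobian matrix of the system (\ref{e-D}) is then diagonally dominant. So all
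solutions are simple, and $p\in\cP(N)$.\smallskip

{\bf Step 2. A path towards the threshold.} Start at $c=-\gamma/\eps$, where
$p=(Q-\gamma)/\eps$. Label the roots of $Q-\gamma$ as follows. The root near
$\alpha_a$ has label $a$, and the roots where $\varphi=+\sqrt\gamma$ and
$\varphi=-\sqrt\gamma$ have labels $u$ and $v$ respectively. By \S\ref{s-code}, we
may compute $\Gamma_N$ at this base point.

Move $c$ along the real axis to $-C$. Then follow a fixed arc in the disk
$|c|\le C$, which leads to $\theta$, avoids all other thresholds, and ends with a
horizontal segment approaching $\theta$ from the right. Stop at
$c=\theta+M\sqrt\eps$, where $M$ is a large constant. Call the resulting path
$\beta$.

On the first part of $\beta$, both $D_j$ and $\theta_j-c$ lie within distance
$|c|/2$ of the positive number $-c$. On the second part, (\ref{e-est2}) gives
$$|D_j-(\theta_j-c)|~\le~|\theta_j-c|/2\,,$$
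provided that $M$ is large and then $\eps$ is small. Thus (\ref{e-low}) holds along
$\beta$, and the ratio $D_j/(\theta_j-c)$ always has argument between $-\pi/3$ and
$\pi/3$.

For each threshold $\theta'$, continue $\sqrt{\theta'-c}$ along $\beta$, starting
with the branch with positive real part. At a position of type $*$, the number
$$\frac{\varphi(x_j)}{\sqrt\eps\,\sqrt{\theta_j-c}}$$
is a square root of $D_j/(\theta_j-c)$. Hence it stays within an angle of $\pi/6$
of the positive real axis, or else of the negative real axis. Call this choice the
\df{sign} of the position. At the base point the sign is $+$ for the letter $u$,
and $-$ for the letter $v$. Consequently, {\it the code of a solution can be read
off from its types and signs at the endpoint of $\beta$.}\smallskip

{\bf Step 3. A small loop.} Now put $c=\theta+\sqrt\eps\,e$ with $|e|\le M$. At a
passive position, (\ref{e-D}) and (\ref{e-est2}) give
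\begin{equation}\label{e-pass}
x_j~=~\pm\sqrt\eps\,\sqrt{\theta_j-\theta}~+~O(\eps)\,,
\end{equation}
where $\pm$ is the sign of the position, and where the square root is the limit
of the branch chosen above. This sign does not change as $e$ varies. At an active
position, substituting (\ref{e-est}) and (\ref{e-pass}) for the two neighbors, we
obtain
\begin{equation}\label{e-act}
D_j~=~\sqrt\eps\,(\tau_j-e)+O(\eps)\,,
\end{equation}
where
$$\tau_j~=~\begin{cases}
~0&\hbox{if }\bar l\ne*\hbox{ and }\bar r\ne*\,,\\
\pm\sqrt{\theta_{j+1}-\theta}&\hbox{if }\bar r=*\,,\\
\pm\, b\,\sqrt{\theta_{j-1}-\theta}&\hbox{if }\bar l=*\,.
\end{cases}$$
In the last two cases $\pm$ is the sign of the passive neighbor.

Let $T$ be the finite set of possible values of $\tau_j$. We may assume that $T$
lies in the disk $|e|<M$. In the last two cases, a value which occurs with the sign
$+$ cannot also occur with the sign $-$. In fact the square of $\tau_j$ determines
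the threshold of the neighbor, and $\tau_j\ne0$. In all three cases, it follows that
there is a subset $T_0\subset T$ with the following property: {\it an active
position has $\tau_j\in T_0$ if and only if its neighbors have code letters $l$ and
$r$.}

Choose a loop in the disk $|e|\le M$, based at $e=M$ and avoiding $T$, which has
winding number one around each point of $T_0$ and zero around the other points of
$T$. By (\ref{e-est2}) and (\ref{e-act}), the inequality (\ref{e-low}) holds along
this loop when $\eps$ is small. At an active position,
$$\varphi(x_j)^2~=~\eps^{3/2}\,(\tau_j-e)\,\big(1+O(\sqrt\eps)\big)\,.$$
So the sign of the position is reversed by continuation around the loop if and
only if $\tau_j\in T_0$. All types, and all passive signs, are unchanged.

Follow $\beta$, then this loop, and then $\beta$ backwards. By Step 2, the effect
on codes is exactly $\sw{l}{u,v}{r}$.\qed

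\section{Blocks and Transitivity}\label{s-block}

The rest of the argument is combinatorial. Let $\cG$ be the group generated by the
switches and the permutations of the alphabet, acting on the periodic sequences in
$A^\Z$. If $b\ne0,1$, then Lemma~\ref{l-perm} and Theorem~\ref{t-sw} show that
$\Gamma_N$ contains the image of $\cG$. Thus the following will complete the proof
of Theorem~\ref{t-irr}.

\begin{theo}\label{t-trans}
For $d\ge3$, the group $\cG$ acts transitively on $X_n$ for every $n$.
\end{theo}

A switch sees only three consecutive letters, and may change a long sequence in
many places at once. We will follow just one portion of the sequence, and make it
grow. (For the action of the full automorphism group of a shift on periodic orbits,
see Boyle, Lind and Rudolph \cite{BLR}. Salo \cite{Sa} constructs a finitely
generated subgroup which is transitive on non-zero sequences of finite support.)

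\begin{definition}
A \df{block} is a finite word $0^kw$, where $k\ge1$ and where the \df{body} $w$ is a
non-empty word with no zeros. Let $\cB_L$ be the set of blocks of length $L$.
\end{definition}

If a periodic sequence contains both zero and non-zero letters, it breaks up
uniquely into blocks, by making a \df{cut} wherever a non-zero letter is followed
by a zero. For a sequence in $X_n$, these blocks have length at most $n$.

Let $G\subset\cG$ be generated by the following four kinds of element. Here
$u,v,y$ denote non-zero letters.
\begin{itemize}
\item[{\bf(a)}] The \df{push} $\sw{0}{0,u}{y}$, with $u\ne y$. For each $k\ge2$ it
exchanges the blocks $0^k\,y\cdots$ and $0^{k-1}\,u\,y\cdots$.
\item[{\bf(b)}] The \df{head change} $\sw{0}{u,v}{y}$. It exchanges the bodies
$u\,y\cdots$ and $v\,y\cdots$.
\item[{\bf(c)}] The \df{tail change} $\sw{y}{u,v}{0}$. It exchanges the bodies
$\cdots y\,u$ and $\cdots y\,v$.
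\item[{\bf(d)}] The permutations of the alphabet which fix $0$.
\end{itemize}
None of these creates or destroys a cut. Hence {\it $G$ acts on each set $\cB_L$, and
it acts on a sequence by acting on each block separately.} Note that head changes
and tail changes fix every block whose body is a single letter.

\begin{lem}\label{l-eat}
A block of length $L$ with last letter $s$ can be carried to $0^{L-1}s$ by pushes
and head changes. In particular $G$ is transitive on $\cB_L$.
\end{lem}

{\bf Proof.} Suppose that the body begins with $u\,y$. Since there are at least two
non-zero letters, we may assume after a head change that $u\ne y$. The push
$\sw{0}{0,u}{y}$ then shortens the body.\qed

\begin{lem}\label{l-grow}
If the longest block of a sequence in $X_n$ has length $L<n$, then some element of
$\cG$ carries it to a sequence with a block of length greater than $L$.
\end{lem}

{\bf Proof.} Some block $B$ of length $L$ is followed by a block $B'\ne B$, since
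otherwise the sequence would be fixed by $\sigma^L$. We will use $G$ to arrange the
following, where $s$ is the last letter of $B$.
\begin{itemize}
\item[$(\star)$] The block $B'$ begins with $0f$ for some letter $f\ne0,s$. The
block $B$ does not begin with $0f$, and does not contain $ss$.
\end{itemize}
Given $(\star)$, apply the switch $\sw{s}{0,s}{f}$, which exchanges the patterns
$s0f$ and $ssf$. It changes the first letter of $B'$ to $s$, and it changes no
letter of $B$. Whatever it may do elsewhere, the new sequence contains the word
$Bs$, which lies in a single block. This will prove the lemma.

To arrange $(\star)$, first use Lemma~\ref{l-eat} to make $B=0^{L-1}s$. The next
block $B'=0^mw$ is still different from $B$, and has length at most $L$.\smallskip

{\bf Case 1.} Suppose that $m=1$. If $w$ does not begin with $s$, then $(\star)$
holds. If $w$ begins with $s$ and has at least two letters, then a head change
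alters its first letter and fixes $B$, so again we obtain $(\star)$.

There remains $B'=0s$. Then $L\ge3$, since $B'\ne B$. Choose $t\ne0,s$. A push, a
tail change, and Lemma~\ref{l-eat} transform $B$ as follows:
$$0^{L-1}s~\mapsto~0^{L-2}\,t\,s~\mapsto~0^{L-2}\,t\,t~\mapsto~0^{L-1}t\,.$$
All of these moves fix the block $0s$. Now $(\star)$ holds, with $t$ as the last
letter of $B$.\smallskip

{\bf Case 2.} Suppose that $m\ge2$. Apply $m-1$ pushes in succession, each chosen
to lengthen the body of $B'$. Then $B'$ begins with $0\,f\,y$, where $f$ and $y$ are
distinct non-zero letters.

Each of these pushes either fixes $B$, or removes the first letter of its body, or
adds a new first letter which is different from the old one. Hence the body of $B$
still ends with $s$, and has no two equal adjacent letters. Furthermore $B$ still
begins with $00$. This is clear if $m\le L-2$, since at most $m-1$ of its $L-1$
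zeros have been used. If $m=L-1$, then we started with $B'=0^{L-1}t$ where $t\ne s$.
The first push then fixes $B$, so at most $m-2=L-3$ zeros have been used.

If $f\ne s$, this proves $(\star)$. If $f=s$, apply the head change
$\sw{0}{s,y}{y}$. Afterwards $B'$ begins with $0y$, where $y\ne s$. The only possible
effect on $B$ is to replace an initial $s\,y$ of its body by $y\,y$, which does not
create $ss$. Thus $(\star)$ holds in this case also.\qed

\begin{ex}
Writing one period of each sequence, the last part of Case 1 joins the two blocks of
$(001\,01)^\infty$ in five steps:
$$001\,01~\mapsto~021\,01~\mapsto~022\,01~\mapsto~012\,01~\mapsto~002\,01
~\mapsto~00221\,.$$
\end{ex}

{\bf Proof of Theorem \ref{t-trans}.} For $n\le2$, permutations of the alphabet
suffice. Let $n\ge3$. After permuting the alphabet, a given sequence in $X_n$
contains both zero and non-zero letters. Applying Lemma~\ref{l-grow} repeatedly, we
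reach a sequence with a block of length $n$. By Lemma~\ref{l-eat}, we can then reach
some shift of $(0^{n-1}1)^\infty$. Finally, the switches $\sw{0}{0,2}{1}$ and
$\sw{2}{0,1}{0}$, followed by the transposition of the letters $1$ and $2$, act on
one period by
$$0^{n-2}\,0\,1~\mapsto~0^{n-2}\,2\,1~\mapsto~0^{n-2}\,2\,0~\mapsto~0^{n-2}\,1\,0\,.$$
Hence all shifts of $(0^{n-1}1)^\infty$ lie in one orbit.\qed

\section{The Galois Group}\label{s-gal}

To prove Theorem~\ref{t-gal}, we must find elements of $\cG$ which move very few
sequences. We will use a form of Jordan's classical argument with $3$-cycles.

Suppose that a group acts transitively on a finite set $\Omega$, and let $\Delta$ be
a normal subgroup. Join two points of $\Omega$ if both are moved by some element of
$\Delta$ which acts as a $3$-cycle. Call two points \df{linked} if they lie in the
same component of the resulting graph.

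\begin{lem}\label{l-jor}
Suppose that the points of $S\subset\Omega$ are all linked to each other, and that
each element of some generating set of the group carries at least one point of $S$
into $S$. Then the image of $\Delta$ contains the alternating group $\Alt(\Omega)$.
\end{lem}

{\bf Proof.} Since $\Delta$ is normal, the group permutes the components of the
graph. Each generator preserves the component which contains $S$. By transitivity,
this component is all of $\Omega$. But a collection of $3$-cycles with connected
graph generates the alternating group.\qed

\begin{lem}\label{l-alt}
For $n\ge3$, the image of $G$ in the group of permutations of $\cB_n$ contains
$\Alt(\cB_n)$.
\end{lem}

{\bf Proof.} Take non-zero letters $u\ne v$ and $y\ne z$, and consider the head
change $\sw{0}{u,v}{y}$ and the tail change $\sw{u}{y,z}{0}$. Both act trivially on
bodies of length one. They commute on bodies of length at least three, since
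neither one reads the letter which the other changes. On bodies of length two they
are the transpositions $uy\leftrightarrow vy$ and $uy\leftrightarrow uz$. Therefore
their commutator acts on $\cB_n$ as a $3$-cycle, moving the blocks with bodies $uy$,
$vy$ and $uz$.

Let $S\subset\cB_n$ consist of the blocks with a body of length two. Taking
$\Delta=G$, we have shown that all points of $S$ are linked. Generators of types
{\bf(b)}, {\bf(c)}, {\bf(d)} preserve $S$, and the push $\sw{0}{0,u}{y}$ fixes
$0^{n-2}uu$. Now apply Lemmas \ref{l-eat} and \ref{l-jor}.\qed

\begin{lem}\label{l-K}
For $n\ge3$, every element of $K_n$ is induced by an element of $\cG$ which fixes
all sequences of period less than $n$.
\end{lem}

{\bf Proof.} Let $\Delta$ be the group of those elements of $K_n$ which are induced
in this way. It is a normal subgroup of the image of $\cG$ in $W_n$. If
$x,y,z\in X_n$ lie in different cycles, write $(x~y~z)$ for the element of $K_n$
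which maps $x\mapsto y\mapsto z\mapsto x$, and which fixes every point of the other
cycles.\smallskip

{\bf Step 1. Three-cycles.} Let $G_0\subset G$ be the kernel of the action of $G$ on
the constant sequences and on the sets $\cB_2,\ldots,\cB_{n-1}$. Each of these sets
has fewer elements than $\cB_n$, and $\cB_n$ has at least six. Hence the simple group
$\Alt(\cB_n)$ is not a composition factor of $G/G_0$. By Lemma~\ref{l-alt}, it follows
that $G_0$ acts non-trivially on $\cB_n$. Since $G_0$ is normal, its image contains
$\Alt(\cB_n)$.

The group $G$ acts on sequences without zeros simply by permuting the alphabet, so
$G_0$ fixes all such sequences. It also fixes the zero sequence, and every sequence
whose blocks are shorter than $n$. In particular it fixes all sequences of period
less than $n$. For $B\in\cB_n$, let $B^\infty$ be the sequence which repeats $B$,
beginning at position zero. We conclude that
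\begin{equation}\label{e-three}
(B_1^\infty~B_2^\infty~B_3^\infty)~\in~\Delta
\end{equation}
for any three distinct blocks $B_1,B_2,B_3\in\cB_n$.\smallskip

{\bf Step 2. Permutations of the cycles.} Let $\Omega$ be the set of cycles in $X_n$,
on which $\cG$ is transitive by Theorem~\ref{t-trans}. Let $S$ consist of the cycles
of the sequences $B^\infty$. By (\ref{e-three}), these are all linked. A switch
$\sw{l}{u,v}{r}$ fixes $(0^{n-1}s)^\infty$ unless $\{l,r\}=\{0,s\}$, and there are at
least two choices for $s$. Permutations of the alphabet which fix $0$ preserve $S$.
The transposition of $0$ and $1$ carries the cycle of $(0^{n-1}1)^\infty$ to that of
$(0\,1^{n-1})^\infty$. Thus Lemma~\ref{l-jor} applies, and $\Delta$ maps onto
$\Alt(\Omega)$.\smallskip

{\bf Step 3. Rotations.} Put
$$x=(0^{n-1}2)^\infty,\qquad y=(0^{n-1}1)^\infty,\qquad z=(0^{n-2}11)^\infty.$$
The switch $\sw{2}{0,1}{0}$ fixes $y$ and $z$, and carries $(0^{n-2}21)^\infty$ to
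$\sigma x$. By (\ref{e-three}) and normality, $\Delta$ contains both $(x~y~z)$ and
$(\sigma x~y~z)$. The product $(\sigma x~y~z)\circ(x~y~z)^{-1}$ maps $x$ to $\sigma x$
and $y$ to $\sigma^{-1}y$, and fixes all points of the other cycles. Since
$\Alt(\Omega)$ is doubly transitive, the conjugates of this element generate the
group of all elements of $W_n$ which preserve each cycle and have total rotation
zero. This group is the kernel of $K_n\to\Alt(\Omega)$. Together with Step 2, this
shows that $\Delta=K_n$.\qed\medskip

{\bf Proof of Theorem \ref{t-gal}.} Regard each $K_n$ as a subgroup of
$W_1\times\cdots\times W_N$. We show that $K_n\subset\Gamma_N$ by downward induction,
for $N\ge n\ge3$. Since $K_n$ is perfect, any $k\in K_n$ is a product of commutators
of elements of $K_n$. Lift these elements to $\cG$ by Lemma~\ref{l-K}, and form the
same product of commutators. We obtain an element of $\Gamma_N$ whose component in
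$W_m$ is trivial for $m<n$, is equal to $k$ for $m=n$, and belongs to $K_m$ for $m>n$.
The last components can be cancelled by the induction hypothesis.\qed

\section{Multipliers and Finite Fields}\label{s-app}

Theorem~\ref{t-gal} allows us to replace an arbitrary collection of cycles by a
convenient one. Here are two consequences.

The two multipliers of a cycle of period $n$ have product $b^n$, so they are
determined by their sum, the \df{trace} of the cycle. Locally on $\cP(N)$, each trace
is a holomorphic function of $p$. Modulo affine conjugacy our family has dimension
$d-1$, so at most $d-1$ traces can be independent. Cantat and Dujardin \cite{CD} study
the extent to which the multipliers of all cycles together determine a H\'enon map.
The next statement concerns individual cycles. It is the analogue of a theorem of
Gorbovickis \cite{Go} in one variable, and follows his strategy of using
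irreducibility to reduce to a single computation.

\begin{coro}
Let $d\ge3$ and $b\ne0,1$. The traces of any $d-1$ distinct cycles, of periods
$n_1,\ldots,n_{d-1}\ge3$, are algebraically independent functions of $p$.
\end{coro}

{\bf Proof.} An algebraic relation is preserved by analytic continuation. For $n\ge3$
we have $r_n\ge d(d-1)\ge d+1$, so the alternating group on $r_n$ objects is
$(d-1)$-fold transitive. By Theorem~\ref{t-gal}, we may therefore assume that the
$i$-th cycle has code $(0^{n_i-1}\,i)^\infty$.

Let $P$ be a labeled polynomial with roots $\omega_a$, and put
$\lambda_a=P'(\omega_a)$. For $p=P/\eps$, the trace of the $i$-th cycle, multiplied by
$\eps^{n_i}$, converges locally uniformly in $P$ to
$$t_i(P)~=~\lambda_0^{\,n_i-1}\lambda_i$$
as $\eps\to0$. So it suffices to show that the differentials of the $t_i$ are linearly
independent at one point. Take $P=x^d-x$, with $\omega_0=0$, so that the other
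$\omega_i$ are the $(d-1)$-st roots of unity. For a variation $\delta P=h$ we have
$$\delta\lambda_a~=~h'(\omega_a)-P''(\omega_a)\,h(\omega_a)/\lambda_a\,.$$
If $h=x^k$ with $0\le k\le d-2$ and $k\ne1$, this gives $\delta\lambda_0=0$ and
$$\frac{\delta t_i}{t_i}~=~\frac{k-d}{d-1}\;\omega_i^{\,k-1}\,.$$
These $d-2$ vectors span the hyperplane of vectors with sum zero in $\C^{d-1}$. The
variation $h=P$ gives the vector $(n_1,\ldots,n_{d-1})$, which lies outside of this
hyperplane.\qed\medskip

Roberts and Vivaldi \cite{RV} found experimentally that a non-integrable polynomial
automorphism without a reversing symmetry, reduced modulo a large prime, has cycle
statistics like those of a random permutation. For a random permutation of a large
set, the number of cycles of length $n$ is asymptotically Poisson, with $k$-th
factorial moment $n^{-k}$. We can confirm this prediction for a fixed period and a
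large range of $k$, on average over the maps with a given Jacobian.

\begin{coro}
Let $d\ge3$, let $b\ne0,1$ be rational, and fix $n\ge3$ and $1\le k\le r_n-2$. For a
large prime $q$ and a polynomial $p\in\F_q[x]$ of degree $d$, let $\nu(p)$ be the
number of cycles of length $n$ of $H_p$ in $\F_q^{\,2}$. Then the average over $p$ of
$$\nu(p)\,\big(\nu(p)-1\big)\cdots\big(\nu(p)-k+1\big)$$
is equal to $n^{-k}+O(q^{-1/2})$ as $q\to\infty$.
\end{coro}

{\bf Proof.} Let $Y$ be the variety, defined over $\Q$, which parametrizes a
polynomial $p$ of degree $d$ together with an ordered list of $k$ points of period
exactly $n$, lying in distinct cycles. The projection $Y\to\cP$ has finite fibers.
Since $k\le r_n-2$, the group $K_n$ is transitive on such lists. Hence
Theorem~\ref{t-gal} shows that $Y$ has just one geometrically irreducible component of
the maximal dimension $d+1$. The same is then true modulo every large prime. By the
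estimate of Lang and Weil \cite{LW}, the number of points of $Y(\F_q)$ is
$q^{d+1}+O(q^{d+1/2})$. On the other hand, this number is $n^k$ times the sum of the
displayed product over the $(q-1)q^d$ polynomials $p$.\qed

\end{document}
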